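\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Assumptions}[Theorem]{Assumptions}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\fp}{\operatorname{f.p.}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\dn}{\partial_{\mathrm n}}
\newcommand{\db}{\bar\partial}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\allowdisplaybreaks

\begin{document}

\title[Partition functions without rotational symmetry]{Partition functions of two-dimensional Coulomb gases with root- and jump-type singularities, without rotational symmetry}
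\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider determinantal Coulomb gases in the plane whose weight has a point charge and a root- and jump-type singularity along a smooth Jordan curve in the bulk. For smooth potentials with a connected, smoothly bounded droplet, we expand the free energy to all orders and compute every term down to the constant. No symmetry or analyticity is assumed. This extends a theorem of Noda on radial potentials and centered circles, and replaces its error $O(n^{-1/12}\log^3n)$ by the optimal $O(n^{-1/2})$. Special cases are the full counting statistics of a smooth bulk domain and, for the trivial weight, the expansion predicted by Jancovici--Manificat--Pisani and Zabrodin--Wiegmann at $\beta=2$.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Write $dA=d^2z/\pi$ and $\Delta=\partial\db=\frac14\nabla^2$. For a potential $Q$ and $\alpha>-1$, we study the partition function
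\begin{equation}\label{Z}
Z_n[Q,\omega]:=\int_{\C^n}\prod_{j<k}|z_k-z_j|^2\prod_{j=1}^n|z_j|^{2\alpha}e^{-nQ(z_j)}\omega(z_j)\,dA(z_j).
\end{equation}
The weight $\omega$ is singular along the boundary $\Gamma=\{\ell=0\}$ of a Jordan domain $\Omega=\{\ell<0\}$:
\begin{equation}\label{omega}
\omega=e^{g},\qquad g:=a\log|\ell|+u\mathbf 1_\Omega+\mathsf f,\qquad a>-1,
\end{equation}
where $\ell$ and $\mathsf f$ are fixed real functions. If $\mathbb E$ refers to the random normal matrix ensemble with partition function $Z_n[Q,1]$, then
\[
\mathcal E_{n,u,a}:=\frac{Z_n[Q,\omega]}{Z_n[Q,1]}=\mathbb E\prod_{j=1}^n\omega(z_j).
\]

The circular weight, $\ell=|z|-\rho$ and $\mathsf f=0$, was introduced by Byun and Charlier \cite{BC}, who treated $Q=|z|^{2b}$ and $a\in\mathbb N$. For this weight, all $a>-1$, and radial potentials whose droplet is a disk, Noda \cite{N1} proved
\begin{equation}\label{noda}
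\log\mathcal E_{n,u,a}=C_1n+C_2\sqrt n+C_3+O\bigl(n^{-1/12}\log^3n\bigr).
\end{equation}
That paper predicts that the true error is $O(n^{-1/2})$, and leaves the geometric meaning of the coefficients open. Its proof depends on rotational symmetry, which makes \eqref{Z} a product of one-dimensional integrals.

\emph{We remove the symmetry of both $Q$ and $\Gamma$, express $C_1,C_2,C_3$ geometrically, prove the predicted error bound, and continue the expansion to all orders. We do the same for $Z_n[Q,\omega]$ itself.}

Let $\sigma_Q$ be the equilibrium measure, which minimizes
$I_Q[\sigma]=\iint\log\frac1{|z-w|}\,d\sigma\,d\sigma+\int Q\,d\sigma$
among probability measures, and let $S$ be its support, the droplet \cite{ST}. Put $\check Q(z)=2\int\log|z-w|\,d\sigma_Q(w)+c$, with $c$ chosen so that $\check Q=Q$ on $S$. ``Smooth'' means $C^\infty$.

\begin{Assumptions}\label{A}\leavevmode
\begin{enumerate}
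\item $Q$ is lower semicontinuous and $\liminf_{|z|\to\infty}Q(z)/(2\log|z|)>1$.
\item $Q$ is smooth with $\Delta Q>0$ in a neighborhood of $S$, and $Q>\check Q$ off $S$.
\item $S$ is the closure of a connected domain bounded by $\nu+1$ disjoint smooth Jordan curves, and $0\in\operatorname{int}S$.
\item $\Gamma\subset\operatorname{int}S\setminus\{0\}$ and $\nabla\ell\ne0$ on $\Gamma$. The functions $\ell,\mathsf f$ are continuous on $\C$, and near $S$ they are smooth functions of the polar coordinates $(r,\theta)$, $r\ge0$. At infinity, $\log|\ell|$ and $\mathsf f$ are $O(\log|z|)$.
\end{enumerate}
\end{Assumptions}

Then $d\sigma_Q=\Delta Q\,\mathbf 1_S\,dA$. Polar coordinates appear in (4) in order to admit $\ell=|z|-\rho$.

Put $L:=\frac12\log\Delta Q$, and let $\dn$ be the derivative along the outer normal of $\Omega$ or $S$. The length and total geodesic curvature of $\Gamma$ in the metric $4\Delta Q\,|dz|^2$ are
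\[
|\Gamma|_Q=2\oint_\Gamma\sqrt{\Delta Q}\,|dz|,\qquad K_\Gamma=2\pi+\oint_\Gamma\dn L\,|dz|.
\]
For $u$ in the strip $\Sigma:=\{|\im u|<\pi\}$, let $w_{a,u}(x):=|x|^ae^{u\mathbf 1_{x<0}}$ and
\[
\mathcal H(x):=\int_\R w_{a,u}(x+y)\frac{e^{-y^2/2}}{\sqrt{2\pi}}\,dy
=\frac{\Gamma(a+1)}{\sqrt{2\pi}}e^{-x^2/4}\bigl(e^uD_{-a-1}(x)+D_{-a-1}(-x)\bigr).
\]
This combination of parabolic cylinder functions is the one in \cite{N1}. It avoids $(-\infty,0]$, and $\mathcal G:=\log\mathcal H-\log w_{a,u}$ equals $\frac{a(a-1)}{2x^2}+O(x^{-4})$ as $x\to\pm\infty$. Set
\[
\mathcal I_0(u,a):=\int_\R\mathcal G(x)\,dx,\qquad
\mathcal I_1(u,a):=\int_0^\infty x\bigl(\mathcal G(x)-\mathcal G(-x)\bigr)\,dx .
\]

We begin with $\mathrm N_\Omega:=\#\{j:z_j\in\Omega\}$. Here the shape of the droplet plays no role.

\begin{Theorem}[counting statistics]\label{Tcount}
Let $Q\in C^2(\C)$ satisfy Assumption~\ref{A}(1). Let $\Omega$ be a smooth Jordan domain with $0\notin\Gamma$, whose closure lies in an open subset of $S$ on which $Q$ is smooth and $\Delta Q>0$. Then there are holomorphic functions $C_j$ on $\Sigma$ such that, locally uniformly in $\Sigma$,
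\[
\log\mathbb E\,e^{u\mathrm N_\Omega}\sim\sum_{j\ge1}C_j(u)\,n^{(3-j)/2},
\]
where $C_1=u\,\sigma_Q(\Omega)$,
\[
C_2=\frac{|\Gamma|_Q}{4\pi}\,\mathcal I_0(u,0),\qquad
C_3=-\Bigl(\frac12+\alpha\mathbf 1_\Omega(0)\Bigr)u+\frac{K_\Gamma}{6\pi}\bigl(u+\mathcal I_1(u,0)\bigr).
\]
\end{Theorem}

Since $\mathcal I_0$ is even and $\mathcal I_1$ is odd in $u$, Cauchy's formula gives the following.

\begin{Corollary}
For $j\ge2$, the $j$-th cumulant of $\mathrm N_\Omega$ is
$\frac{|\Gamma|_Q}{4\pi}\partial_u^j\mathcal I_0(0,0)\sqrt n+O(n^{-1/2})$ if $j$ is even, and
$\frac{K_\Gamma}{6\pi}\partial_u^j\mathcal I_1(0,0)+O(n^{-1/2})$ if $j$ is odd.
\end{Corollary}

For general weights the edge of the droplet contributes. Let $\eta^S$ be the function equal to $\eta$ on $S$ and to the bounded harmonic extension of $\eta|_{\partial S}$ off $S$. The derivative $\dn\eta^S$ is taken from outside $S$. For smooth $\eta$, put $\mathcal D(\eta):=\int_\C|\nabla\eta^S|^2d^2z$. For the singular function $g$, let $\mathsf d$ be the signed distance to $\Gamma$ in the metric above, write $g=\log w_{a,u}(\mathsf d)+g_{\rm reg}$ near $\Gamma$, and put
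\begin{align*}
\mathcal D(g)&:=\lim_{\epsilon\to0}\Bigl(\int_{\C\setminus\{|\mathsf d|\le\epsilon\}}|\nabla g^S|^2d^2z-\frac{2a^2|\Gamma|_Q}{\epsilon}\Bigr)-2u\oint_\Gamma\dn g_{\rm reg}\,|dz|,\\
\mathsf e(g)&:=\int_Sg\,\Delta L\,dA+\frac1{8\pi}\oint_{\partial S}\bigl(\dn g-2g\,\dn(L-L^S)\bigr)|dz| .
\end{align*}
Our main result is the following.

\begin{Theorem}[root- and jump-type statistics]\label{Tmain}
Under Assumptions~\ref{A}, uniformly for $(u,a)$ in compact subsets of $\Sigma\times(-1,\infty)$,
\begin{equation}\label{main}
\log\mathcal E_{n,u,a}=C_1n+C_2\sqrt n+C_3+O(n^{-1/2}),
\end{equation}
where
\begin{gather}
C_1=\int g\,d\sigma_Q,\qquad C_2=\frac{|\Gamma|_Q}{4\pi}\,\mathcal I_0(u,a),\notag\\
C_3=\frac{\mathcal D(g)}{8\pi}+\mathsf e(g)+\alpha\bigl(g^S(\infty)-g(0)\bigr)
+\frac{K_\Gamma}{2\pi}\Bigl(\frac{\mathcal I_1(u,a)}3-\frac{(a+2)u}{12}\Bigr).\label{C3}
\end{gather}
With the same uniformity there is a complete expansion, with coefficients holomorphic in $u$,
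\begin{equation}\label{full}
\log\mathcal E_{n,u,a}\sim\sum_{j\ge1}C_jn^{(3-j)/2}+\log n\sum_{k\ge1}C_k'n^{-k}.
\end{equation}
All $C_k'$ vanish if $\ell$ and $\mathsf f$ are smooth at $0$.

For the circular weight, \eqref{main} also holds under the hypotheses of \cite{N1}: $Q$ is radial, subharmonic and satisfies {\rm(1)}; $S=\{|z|\le r_1\}$ with $0<\rho<r_1$; and $Q\in C^6$, $\Delta Q>0$ near $S$. In fact $C^5$ suffices.
\end{Theorem}

\begin{Remark}
The error in \eqref{main} is optimal. For $Q=|z|^2$, $\alpha=0$ and $\Omega=\{|z|<\rho\}$ with $\rho<1$, one has $\operatorname{Var}\mathrm N_\Omega=\rho\sqrt{n/\pi}-(16\rho\sqrt{\pi n})^{-1}+o(n^{-1/2})$, see \cite{Ch}. So $C_4\not\equiv0$. The strip is optimal too, because $\mathcal E_{n,u,a}$ has zeros on $\partial\Sigma$; see Section~\ref{complex}.
\end{Remark}

We turn to the partition function. Let $H_0,\dots,H_\nu$ be the components of $\widehat\C\setminus S$, with base points $b_0=\infty\in H_0$ and $b_i\in H_i$. Put $\varsigma_0=1$, and $\varsigma_i=-1$ for $i\ge1$. Let $\phi_i$ map $H_i$ conformally onto the exterior of the unit disk, with $\phi_i(b_i)=\infty$. On $H_i$ we use
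\begin{equation}\label{coord}
\xi=x+\mathrm i\theta:=\log\phi_i,\qquad \varphi_i:=\log|dz/d\xi|-\varsigma_ix .
\end{equation}
The function $\varphi_i$ is bounded and harmonic, and $\varphi_0(\infty)=\log\capa S$. With $\kappa$ the signed curvature of $\partial S$ (positive for a disk), define
\begin{align*}
\mathcal P(S)&:=\sum_{i=0}^\nu\Bigl(\frac1{24\pi}\int_{H_i}|\nabla\varphi_i|^2d^2z-\frac{\varsigma_i}6\varphi_i(b_i)\Bigr)
-\frac1{24\pi}\Bigl(\int_S|\nabla L|^2d^2z+2\oint_{\partial S}\kappa L\,|dz|\Bigr),\\
F_Q&:=\mathcal P(S)+\frac{\mathcal D(L)}{8\pi}-\frac1{16\pi}\oint_{\partial S}\dn L\,|dz| .
\end{align*}

\begin{Theorem}[partition function]\label{TZ}
Let $\chi=1-\nu$ be the Euler characteristic of $S$, and let $G$ be the Barnes function. Under Assumptions~\ref{A}, with the same uniformity as above,
\begin{align*}
\log Z_n[Q,\omega]={}&-I_Q[\sigma_Q]\,n^2+\frac12n\log n
+\Bigl(\frac{\log2\pi}2-1+\int(2\alpha\log|z|-L)\,d\sigma_Q+C_1\Bigr)n\\
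&+C_2\sqrt n+\Bigl(\frac{6-\chi}{12}+\frac{\alpha^2}2\Bigr)\log n\\
&+\chi\zeta'(-1)+\frac{1+\alpha}2\log2\pi-\log G(1+\alpha)+\mathcal C(S)+O(n^{-1/2}),
\end{align*}
where
\[
\mathcal C(S):=F_Q+\alpha\bigl(L(0)-L^S(\infty)\bigr)+\alpha^2\bigl(L(0)+\log\capa S\bigr)+C_3 .
\]
The remainder has a complete expansion of the type \eqref{full}. If $\omega\equiv1$, it is $O(1/n)$ and has a complete expansion in powers of $1/n$.
\end{Theorem}

\begin{Remark}
For $\alpha=0$ and $\omega\equiv1$, the coefficient of $\log n$ was predicted in \cite{JMP}, and a constant term of this Polyakov--Alvarez type in \cite{ZW}. The formula for $F_Q$ reduces to that of \cite{BKS} for radial $Q$, and to the Liouville action formula of \cite{BYY} for constant $\Delta Q$. Connectedness cannot be dropped, since spectral gaps produce oscillating terms \cite{ACC}. We do not treat curves that meet $\partial S$, or potentials for which $\Delta Q$ degenerates.
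\end{Remark}

\subsection*{Related works}
For radial potentials, precise disk counting statistics were obtained in \cite{Ch,FL} and free energies in \cite{BKS,ACC}. The paper \cite{N2} combines jumps with hard walls, again radially and with the error in \eqref{noda}.

Without symmetry, Marzo, Molag and Ortega-Cerd\`a \cite{MMO} found the leading term of $\operatorname{Var}\mathrm N_\Omega$. Charles and Estienne \cite{CE} obtained area laws and the asymptotics of each cumulant on compact K\"ahler manifolds. For smooth $g$ and analytic $Q$, the terms $\mathsf e(g)$ and $\mathcal D(g)/8\pi$ are due to Ameur, Hedenmalm and Makarov \cite{AHM}. Point charges were added in \cite{BDHK}, and the third and fourth cumulants were found in \cite{BLS}. The free energy of a general potential was known through order $n$ \cite{LS}. To our knowledge, its constant term was known only for radial potentials and special families, such as those in \cite{BSY,BYY}.

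Several ideas below come from earlier work. Lemma~\ref{norms} is a smooth version, for norms only, of the expansion of Hedenmalm and Wennman \cite{HW}, and its proof uses Hedenmalm's error-function ansatz \cite{He}. That expansion was linked to the Liouville action in \cite{BYY}. Lemma~\ref{pert} adapts approximate reproducing kernels \cite{BBS} and perturbation of a model kernel \cite{DLM} to singular weights. Translation-invariant kernels like \eqref{model} appear in \cite{AKM}. Integrating the Bergman expansion along a path of potentials is the method used on closed surfaces in \cite{Kl}.

\subsection*{Outline}
Up to a negligible error, $Z_n$ depends only on $Q|_S$, so we may redesign $Q$ off $S$. In Section~\ref{global} we do this in such a way that, as particles are added, the holes close and the droplet becomes a disk. The cost of each added particle is computed to all orders. All singularities and all asymmetry then lie in the bulk, which is analyzed in Section~\ref{local}. Section~\ref{proofs} concludes. Appendix~\ref{radial} treats the radial case directly and fixes two universal constants.

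\section{Global analysis: filling the complement of the droplet}\label{global}

Until Section~\ref{complex}, $u$ is real. A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$. In bounds $n^C$, the exponent does not depend on any order of truncation. All estimates are locally uniform in $(\alpha,a,u)$ and in interpolation parameters.

Norms refer to $d\mu=|z|^{2\alpha}\omega e^{-nQ}dA$, and $\Pol_j$ is the space of polynomials of degree at most $j$. Let $\mathcal Z_N[Q,\omega]$ be the Gram determinant of $1,\dots,z^{N-1}$, so that $Z_n=n!\,\mathcal Z_n$.

\begin{Lemma}\label{tools}\leavevmode
\begin{enumerate}
\item[(a)] If $Q$ is Lipschitz and $p$ is holomorphic in a fixed neighborhood of a compact set, then $|p|e^{-nQ/2}\le n^C\|p\|$ on that set.
\item[(b)] Let $\Phi$ be subharmonic on $\C$, with $\nabla\Phi=O(n)$ on compact sets and $\Phi-2j\log|z|$ bounded near $\infty$. Suppose $\Phi\le nQ+C$ everywhere and $\Phi\le nQ-cn\log|z|$ outside a fixed disk. If $k$ is smooth, holomorphic outside a fixed disk, and $O(|z|^j)$ at $\infty$, then
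$\operatorname{dist}(k,\Pol_j)\le n^C\sup|\db k|e^{-\Phi/2}$.
\item[(c)] Let $K$ lie in a closed subspace $X\subset L^2(\mu)$. If $\operatorname{dist}(k,X)\le\delta$ and $|\av{p,K-k}|\le\delta\|p\|$ for all $p\in X$, then $\|K-k\|\le2\delta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Choose $r>0$ so small that $(|z|^{2\alpha}\omega)^{-r/(2-r)}$ is locally integrable. Apply the sub-mean value inequality for $|p|^r$ on a disk of radius $1/n$, and then H\"older's inequality.

(b) By \cite[Theorem 4.4.2]{Ho}, there is $v$ with $\db v=\db k$ and
\[
\int|v|^2e^{-\Phi}(1+|z|^2)^{-2}\,dA\le\int|\db k|^2e^{-\Phi}\,dA .
\]
Near $\infty$, $v$ is holomorphic, hence $O(|z|^j)$. So $k-v\in\Pol_j$. On a large fixed disk, the Cauchy--Pompeiu formula at scale $1/n$ gives $|v|e^{-\Phi/2}\le n^C\sup|\db k|e^{-\Phi/2}$, and $|z|^{2\alpha}\omega$ is integrable there. Outside that disk, $d\mu\le e^{-\Phi}(1+|z|^2)^{-2}dA$.

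(c) The projection of $k$ onto $X$ is within $\delta$ of both $k$ and $K$.
\end{proof}

\subsection{Changing the potential off the droplet}
We use the classical fact that, for a smooth family of smooth Jordan domains, conformal maps and solutions of smooth Dirichlet problems are smooth up to the boundary, jointly with the parameter.

\begin{Lemma}\label{foliation}
Each $\overline{H_i}\setminus\{b_i\}$ has a smooth foliation by the boundaries of decreasing Jordan domains $H_{i,t}\ni b_i$, with $H_{i,0}=H_i$ and the following properties. Here $t\in[0,\infty)$ for $i=0$, and $t\in[0,1)$ for $i\ge1$.
\begin{enumerate}
\item The leaves are the circles $|z|^2=1+\nu+t$ for $i=0$ and $t$ large, and the circles $|z-b_i|^2=1-t$ for $i\ge1$ and $t$ close to $1$.
\item If $\mathsf m_{i,t}$ is the harmonic measure of $H_{i,t}$ at $b_i$, then $\sigma_Q+\sum_i\int\mathsf m_{i,t}\,dt=\varrho\,dA$, with $\varrho$ smooth and positive on $\C$.
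\end{enumerate}
\end{Lemma}

\begin{proof}
In the coordinates \eqref{coord}, we seek leaves $x=X(t,\theta)$ with $X(0,\cdot)=0$. Let $P[X]\,d\theta$ be the harmonic measure of $\{x>X\}$ at $x=+\infty$. The condition $\varrho=\Delta Q$ reads
\begin{equation}\label{HS}
\pi^{-1}\Delta Q\,|dz/d\xi|^2\,\partial_tX=P[X(t,\cdot)] .
\end{equation}
Pull the Dirichlet problem back to a fixed half-cylinder and differentiate in $t$. This shows that the $k$-th derivative of the right side at $t=0$ depends only on $\partial_t^lX(0,\cdot)$ for $l\le k$. Hence \eqref{HS} determines a formal Taylor series in $t$ with smooth coefficients. By Borel's lemma, some smooth $X$ solves \eqref{HS} to infinite order at $t=0$. As $P[0]=1/2\pi$, we have $\partial_tX>0$ for small $t$.

Now regard $t$ as a function of $(x,\theta)$. It has been defined for small $x$, and (1) prescribes it for large $x$. In both regions $\partial_xt>0$, and the values in the first are smaller than those in the second. Join the two by any smooth function with $\partial_xt>0$. The resulting density is smooth and positive on $\overline{H_i}\cap\C$, equals $1$ near $b_i$, and agrees with $\Delta Q$ to infinite order on $\partial H_i$.
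\end{proof}

Let $\mathsf G_{i,t}$ be the Green function of $H_{i,t}$ with pole $b_i$, extended by zero. For $\mathbf t=(t_0,\dots,t_\nu)$ put
\[
\check Q_{\mathbf t}:=\check Q+2\sum_i\int_0^{t_i}\mathsf G_{i,t}\,dt,\qquad
S_{\mathbf t}:=\C\setminus\bigcup_iH_{i,t_i},\qquad
\widetilde Q:=\check Q_{(\infty,1,\dots,1)} .
\]
Then $\check Q_{\mathbf t}=\widetilde Q$ on $S_{\mathbf t}$. Elsewhere, apart from the poles, $\check Q_{\mathbf t}$ is harmonic and less than $\widetilde Q$. The function $\check Q_{\mathbf t}+\sum_{i\ge1}t_i\log|z-b_i|^2$ has Laplacian $\varrho\mathbf 1_{S_{\mathbf t}}$, so it is subharmonic and $C^1$. Likewise
\[
\widehat Q:=\widetilde Q+\sum_{i\ge1}\log|z-b_i|^2+\text{const}
\]
has Laplacian $\varrho$, so it is smooth on $\C$.

Multiply $g$ by a cutoff equal to $1$ near $S$ and supported in a small neighborhood of $S$. Call the new weight $\widetilde\omega$. Fix an integer $T$ so large that the region $|z|^2\ge T-3$ is foliated by circles and $\widetilde\omega=1$ there. Integrating the Green functions of these circles and choosing the constant, we get
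\begin{equation}\label{V}
\widehat Q=|z|^2+V,\qquad V\text{ harmonic for }|z|^2\ge T-3,\qquad V(\infty)=0 .
\end{equation}

\begin{Lemma}\label{replace}
The difference $\log\mathcal Z_n[Q,\omega]-\log\mathcal Z_n[\widetilde Q,\widetilde\omega]$ is negligible.
\end{Lemma}

\begin{proof}
Near $S$, the functions $Q$ and $\widetilde Q$ are smooth, and they agree on $S$. So they agree to infinite order on $\partial S$. Near $S$ both exceed $\check Q$ by at least $c\operatorname{dist}(z,S)^2$. Together with Assumptions~\ref{A}(1),(2), this makes
\[
\int e^{n\check Q}\bigl|\omega e^{-nQ}-\widetilde\omega e^{-n\widetilde Q}\bigr|\,|z|^{2\alpha}dA
\]
negligible. If $p\in\Pol_{n-1}$ has norm one for the new measure, then $|p|^2\le n^Ce^{n\check Q}$ on $S$ by Lemma~\ref{tools}(a), and on $\C$ by the maximum principle. So the ratio of the two quadratic forms on $\Pol_{n-1}$ is $1$ up to a negligible error.
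\end{proof}

For the rest of this section, $\mu$ is built from $\widetilde Q$ and $\widetilde\omega$, and $L=\frac12\log\varrho$. Let $f$ be a smooth function on $\C$ equal to $\log(|z|^{2\alpha}\widetilde\omega)$ outside a compact subset of $\operatorname{int}S$, and put $\eta:=f-L$.

\subsection{The cost of one particle}
Let $X_{\mathbf j}$ be the space of rational functions whose only poles are at the $b_i$, with order at most $j_i$. Its natural basis consists of $z^k$ for $0\le k\le j_0$ and $(z-b_i)^{-k}$ for $1\le k\le j_i$. We associate with it $t_0=j_0/n-1$ and $t_i=j_i/n$. Raising the $i$-th order from $j_i-1$ to $j_i$ multiplies the Gram determinant by
\[
\mathsf h:=\min\bigl\{\|p\|^2:\ p\in X_{\mathbf j}\text{ has top Laurent coefficient }1\text{ at }b_i\bigr\}.
\]

Fix $i$, and write $t,b,\varsigma,H$ for $t_i,b_i,\varsigma_i,H_{i,t_i}$. From now on $\phi,x,\theta,\varphi$ refer to $H$, harmonic extensions refer to $S_{\mathbf t}$, $\nabla^2=\partial_x^2+\partial_\theta^2$, and $\av\cdot$ is the mean over $\theta$ at $x=0$. Put
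\[
\psi:=L+\varphi+\varsigma x,\qquad v:=\tfrac12e^{-2\psi},\qquad \mathsf q:=\partial_x(\eta-\eta^S).
\]
Since $\varrho\,dA=\pi^{-1}e^{2\psi}dx\,d\theta$ and $d\mathsf m_{i,t}=d\theta/2\pi$, the leaves have normal velocity $v$ in the coordinate $x$.

\begin{Lemma}\label{norms}
Uniformly for $t$ in compact subsets of its range, and for bounded $\mathbf t$,
\[
\log\mathsf h\sim nc_{-1}(t)+\frac12\log\frac{2\pi}n+\sum_{k\ge0}c_k(t)n^{-k},
\]
with smooth $c_k$. The function $c_{-1}$ does not depend on $\alpha$ or $\omega$, and
\begin{gather*}
c_{-1}'=2\varsigma\varphi(b),\qquad c_0=\eta^S(b)+\varphi(b),\\
c_1=\av{v\Bigl[\tfrac14\nabla^2\bigl(f-\tfrac L2\bigr)+\tfrac14(\mathsf q+\varsigma)^2+\tfrac14\psi_\theta^2-\tfrac1{12}\psi_x^2\Bigr]}.
\end{gather*}
\end{Lemma}

\begin{proof}
In $H$ we have $e^{n\check Q_{\mathbf t}}=|E|^2$, where $E=\phi^{j_i}e^{n\mathcal Q/2}$ and $\mathcal Q$ is bounded and holomorphic. Define $c_{-1}$ so that the top coefficient of $E$ at $b$ has modulus $e^{-nc_{-1}/2}$. Since $\partial_t\check Q_{\mathbf t}=2x$, we get $c_{-1}'=2\varsigma\varphi(b)$.

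We extend all functions holomorphic in $H$ smoothly to a two-sided collar of $\partial H$, smoothly in $t$. Their $\db$-derivatives then vanish in $H$, and hence to infinite order on $\partial H$. In the collar, $|E|^2e^{-n\widetilde Q}=e^{-ns^2}$, where $s$ is a smooth defining function of $\partial H$, positive in $H$. Indeed, $\widetilde Q-n^{-1}\log|E|^2$ vanishes on $\partial H$ together with its gradient, and has second normal derivative $4\varrho$.

\emph{Step 1: the ansatz.} The function $\varpi:=(\phi'/\phi)\db s$ is positive on $\partial H$. We construct $A_k,F_k$ holomorphic in $H$, and $J_k$ smooth in the collar, such that $J_{-1}=0$ and
\begin{equation}\label{rec}
\varpi A_k+\db J_{k-1}-e^f\overline{F_k}=2s\,\db s\,J_k,\qquad F_k(b)=\delta_{k0}.
\end{equation}
It suffices to make the left side vanish on $\partial H$, for then \eqref{rec} defines $J_k$. Let $Y$ be holomorphic and zero-free in $H$, with $|Y|^2=e^f/\varpi$ on $\partial H$. The condition becomes
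\[
A_k/Y-\overline{YF_k}=-\db J_{k-1}/(\varpi Y)\quad\text{on }\partial H .
\]
It is solved uniquely by splitting a Fourier series in $\theta$. In particular $F_0=Y(b)/Y$ and $A_0(b)=|Y(b)|^2$. On $\partial H$, $\varpi$ is a constant multiple of $e^{L-\varphi}$, so
\begin{equation}\label{F0}
\log|F_0|^2=c_0-\eta^S-\varphi,\qquad c_0:=\eta^S(b)+\varphi(b).
\end{equation}
Let $A=\sum_{k<M}n^{-k}A_k$, define $F$ and $J$ likewise, and set
\[
\Xi:=\frac{\phi'}\phi A\int_{-\infty}^se^{-ny^2}dy+\frac1nJe^{-ns^2}.
\]
By \eqref{rec}, $\db\Xi=\overline Fe^{f-ns^2}+O(n^{-M}e^{-ns^2/2})$. Moreover $\Xi=O(e^{-ns^2})$ for $s\le0$, and $\Xi=\sqrt{\pi/n}\,A\phi'/\phi+O(e^{-ns^2})$ for $s\ge0$.

\emph{Step 2: the reproducing property.} Let $\vartheta$ be a cutoff in the collar, equal to $1$ near $\partial H$. Let $P=p/E$, with $p\in X_{\mathbf j}$ of norm one. Then $P$ is holomorphic in $H$, including at $b$. In the collar, Lemma~\ref{tools}(a) gives $|P|\le n^Ce^{ns^2/2}$, and $\db P=O(n|s|^m|P|)$ for every $m$. Integrate $\int\vartheta P\,\db\Xi\,dA$ by parts. The term with $\db P$ is negligible, and so is the part of $\db\vartheta$ in $\{s<0\}$. Cauchy's formula evaluates the part in $\{s>0\}$. Thus
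\begin{equation}\label{repr}
\av{p,\vartheta EF}=\int\vartheta P\overline Fe^{f-ns^2}dA=\sqrt{\pi/n}\,A(b)P(b)+O(n^{C-M}).
\end{equation}
The second equality also holds for $P=F$.

Let $\vartheta_1$ equal $1$ in $H$ and $\vartheta$ elsewhere. Then $\|(\vartheta_1-\vartheta)EF\|$ is negligible. Also $\db(\vartheta_1EF)$ is supported in $S_{\mathbf t}$, away from the pole, and is negligible after multiplication by $e^{-n\widetilde Q/2}$. Clear denominators with $\prod_{l\ge1}(z-b_l)^{j_l}$ and apply Lemma~\ref{tools}(b) with $\Phi=n\check Q_{\mathbf t}+\sum_{l\ge1}j_l\log|z-b_l|^2$. It follows that $\operatorname{dist}(\vartheta EF,X_{\mathbf j})$ is negligible. Lemma~\ref{tools}(c) now gives the norm of the functional $p\mapsto P(b)$. Using \eqref{repr} with $P=F$ to eliminate $A(b)$, we obtain
\[
e^{-nc_{-1}}\mathsf h=\int\vartheta|F|^2e^{f-ns^2}dA+O(n^{C-M}).
\]

\emph{Step 3: Laplace's method.} The last integral has an expansion of the stated form. By \eqref{F0}, $|F_0|^2e^fdA=\pi^{-1}e^k\,dx\,d\theta$ with $k=c_0+(\eta-\eta^S)+\psi+\varsigma x$. At $x=0$,
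\[
k_x=\mathsf q+\varsigma+\psi_x,\qquad k_{xx}=\nabla^2\eta+\psi_{xx}.
\]
Since $\nabla^2(s^2)=4e^{2\psi}$ in $H$, the derivatives $d_m=\partial_x^m(s^2)|_{x=0}$ are
\[
d_2=4e^{2\psi},\qquad d_3=2\psi_xd_2,\qquad d_4=(2\psi_{xx}+4\psi_x^2-2\psi_{\theta\theta}-4\psi_\theta^2)d_2 .
\]
The leading term is $\sqrt{2\pi/n}\,e^{c_0}$. At the next order, $F_1$ contributes $2\re\av{F_1/F_0}=0$. Hence
\begin{align*}
c_1&=\av{\frac{k_{xx}+k_x^2}{2d_2}-\frac{k_xd_3}{2d_2^2}-\frac{d_4}{8d_2^2}+\frac{5d_3^2}{24d_2^3}}\\
&=\av{\frac v2\Bigl[\tfrac12\nabla^2\eta+\tfrac14\nabla^2\psi+\tfrac12(\mathsf q+\varsigma)^2+\tfrac12\psi_\theta^2-\tfrac16\psi_x^2\Bigr]}.
\end{align*}
Finally, $\nabla^2\psi=\nabla^2L$.
\end{proof}

\subsection{Summation}
With $\mathcal D$ and $\mathcal P$ computed for $S_{\mathbf t}$, define
\[
\mathcal F(S_{\mathbf t}):=\frac{\mathcal D(f-L)}{8\pi}+\frac1{8\pi}\oint_{\partial S_{\mathbf t}}\dn\Bigl(f-\frac L2\Bigr)|dz|+\mathcal P(S_{\mathbf t}).
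\]

\begin{Lemma}\label{variation}
We have $\partial_t\mathcal F=c_1-\frac\varsigma2c_0'+\frac1{12}c_{-1}''$.
\end{Lemma}

\begin{proof}
Let a dot denote $\partial_t$ at fixed $\xi$. Then $\dot z=z_\xi\mathcal V$, where $\mathcal V(\xi)$ is bounded, periodic and holomorphic, with $\re\mathcal V=v$ at $x=0$. Put $\Lambda=z_{\xi\xi}/z_\xi$ and $\mathsf p=\re\Lambda=\varphi_x+\varsigma$. Then $\Lambda(+\infty)=\varsigma$ and $\dot\varphi=\re(\mathcal V'+\Lambda\mathcal V)$. In particular $\partial_t\varphi(b)=\varsigma\av v$. At fixed $z$, the function $\partial_t\eta^S$ is harmonic in $H$ with boundary values $v\mathsf q$. So $c_{-1}''=2\av v$ and $c_0'=\av{v(\mathsf q+\varsigma)}$, which gives
\begin{equation}\label{rhs}
c_1-\frac\varsigma2c_0'+\frac{c_{-1}''}{12}
=\tfrac14\av{v\mathsf q^2}+\tfrac14\av{v\nabla^2\bigl(f-\tfrac L2\bigr)}-\tfrac1{12}\av{v(\psi_x^2-3\psi_\theta^2+1)}.
\end{equation}
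By Green's formula,
\[
\partial_t\mathcal D(\eta)=2\pi\av{v\bigl(\eta_x^2-(\eta^S_x)^2-2\mathsf q\eta^S_x\bigr)}=2\pi\av{v\mathsf q^2}.
\]
Together with the divergence theorem, this matches the first two terms of $\mathcal F$ with the first two terms of \eqref{rhs}.

It remains to differentiate $\mathcal P$. Its $i$-th summand has derivative $-\frac16\av{\dot\varphi\,\mathsf p}$. Green's formula gives $\av{\mathsf p\re\mathcal V'}=\av{v\mathsf p_x}=-\av{v\varphi_{\theta\theta}}$. The mean value property of $\Lambda^2\mathcal V$ gives
\[
\av{\mathsf p\re(\Lambda\mathcal V)}=\tfrac12\av{\re(\Lambda^2\mathcal V)+|\Lambda|^2v}=\tfrac12\av{v(1+\mathsf p^2+\varphi_\theta^2)}.
\]
Next, $\partial_t\int_{S_{\mathbf t}}|\nabla L|^2d^2z=2\pi\av{v(L_x^2+L_\theta^2)}$. The Euclidean normal velocity is $ve^\varphi$, the arclength element is $d\mathsf s=e^\varphi d\theta$, and $\kappa=\mathsf pe^{-\varphi}$. Therefore
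\[
\partial_t\oint\kappa L\,d\mathsf s=\oint ve^\varphi(\kappa\,\dn L-L_{\mathsf{ss}})\,d\mathsf s
=2\pi\av{v(\mathsf pL_x-L_{\theta\theta}+\varphi_\theta L_\theta)}.
\]
Adding these, $\partial_t\mathcal P=-\frac1{12}\av{v(\psi_x^2+\psi_\theta^2-2\psi_{\theta\theta}+1)}$. Since $v_\theta=-2\psi_\theta v$, we have $\av{v\psi_{\theta\theta}}=2\av{v\psi_\theta^2}$. This gives the last term of \eqref{rhs}.
\end{proof}

We shall use the standard expansion of the Barnes function, whose remainder has a complete expansion in $1/N$. With $\tau=N/n$,
\begin{multline}\label{barnes}
\sum_{l<N}\log\frac{\Gamma(l+1+\alpha)}{n^{l+1+\alpha}}=N^2\Bigl(\frac{\log\tau}2-\frac34\Bigr)+\frac N2\log\frac{2\pi}n+\alpha N(\log\tau-1)\\
+\Bigl(\frac{\alpha^2}2-\frac1{12}\Bigr)\log N+\zeta'(-1)+\frac\alpha2\log2\pi-\log G(1+\alpha)+O(N^{-1}).
\end{multline}

\begin{Proposition}\label{fill}
Let $N=Tn$ and $\widehat S=\{|z|^2\le T\}$. There is a constant $c$, independent of $\alpha$ and $\omega$, such that
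\begin{multline*}
\log\frac{\mathcal Z_N[\widehat Q,\widetilde\omega]}{\mathcal Z_n[Q,\omega]}
=cn^2+\frac{N-n}2\log\frac{2\pi}n+n\int_{\widehat S\setminus S}(f-L)\varrho\,dA\\
+\nu\Bigl(\zeta'(-1)-\frac{\log n}{12}\Bigr)+\mathcal F(\widehat S)-\mathcal F(S)+O(n^{-1}).
\end{multline*}
The remainder has a complete expansion in $1/n$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{replace}, we may start from $\Pol_{n-1}$ with the new measure. Raise $j_0$ to $(T-\nu)n-1$, and then raise each other $j_i$ from $0$ to $n$. Multiplication by $\prod_{i\ge1}(z-b_i)^n$ carries the final space onto $\Pol_{N-1}$ and turns $\widetilde Q$ into $\widehat Q$, up to a constant. Its determinant in the natural bases is a resultant, of modulus $\prod_{1\le i<l}|b_i-b_l|^{n^2}$. These factors affect only $c$.

Sum Lemma~\ref{norms} over an interval $I$ with endpoints in $\frac1n\mathbb Z$. The left endpoint is included if $i=0$, and the right one if $i\ge1$. The Euler--Maclaurin formula gives a complete expansion beginning with
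\[
n^2\int_Ic_{-1}+\frac{n|I|}2\log\frac{2\pi}n+n\int_I\Bigl(c_0-\frac\varsigma2c_{-1}'\Bigr)+\int_I\Bigl(c_1-\frac\varsigma2c_0'+\frac{c_{-1}''}{12}\Bigr).
\]
Here $c_0-\frac\varsigma2c_{-1}'=\int\eta\,d\mathsf m_{i,t}$, and the last integral is the increment of $\mathcal F$ by Lemma~\ref{variation}.

It remains to treat the final steps in a hole, where $l:=n-j_i<\epsilon n$ with $\epsilon$ small. On $|z-b|^2\le3\epsilon$ we have $\varrho=\widetilde\omega=1$, so
\[
d\mu=|z-b|^{2n}e^{-n|z-b|^2}|Y_n|^2dA,
\]
where $Y_n$ is holomorphic and zero-free, and $|Y_n(b)|^2=e^{c'n+f(b)}$. Let $k=\vartheta(z-b)^{-j_i}/Y_n$, with a radial cutoff $\vartheta$ in this disk equal to $1$ for $|z-b|^2\le2\epsilon$. Angular integration shows that $\av{p,k}$ is exactly a constant times the top coefficient of $p$. By Lemma~\ref{tools}(b), $k/\|k\|$ is exponentially close to $X_{\mathbf j}$. Hence $\mathsf h=e^{c'n+f(b)}\,l!\,n^{-l-1}$, up to a negligible relative error.

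Take $\epsilon n$ to be an integer and use \eqref{barnes} with $\alpha=0$. Apart from a term of order $n^2$, these steps contribute
\[
\frac{\epsilon n}2\log\frac{2\pi}n+\epsilon nf(b)-\frac1{12}\log(\epsilon n)+\zeta'(-1)+O(n^{-1}).
\]
Near this hole $L=0$ and $f$ is harmonic. So its integral of $(f-L)\varrho$ is $\epsilon f(b)$, and filling it changes $\mathcal F$ by exactly $-\frac1{12}\log\epsilon$. The coefficients of both partial sums are smooth functions of the cut $\epsilon$, and their totals cannot depend on it. Adding them proves the claim.
\end{proof}

\section{Local asymptotic analysis in the bulk}\label{local}

In this section $N=Tn$ for an integer $T\ge1$, and $\liminf Q/(2\log|z|)>T$. We assume that $Q$ has a $C^1$ subharmonic minorant $\check Q=2T\log|z|+O(1)$, and that on an open set $U\supset\Gamma$ the function $Q=\check Q$ is smooth with $\Delta Q>0$. This covers the setting of Theorem~\ref{Tcount}, with $T=1$. It also covers $\widehat Q$ with $U=\operatorname{int}\widehat S$.

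Let $\mathbf K$ be the reproducing kernel of $\Pol_{N-1}\subset L^2(\mu)$, and define the one-point function by $R_n\,dA=\mathbf K(z,z)\,d\mu$. If $\mu$ is multiplied by $e^{s\xi}$, then
\begin{equation}\label{diff}
\partial_s\log\mathcal Z_N=\int\xi R_n\,dA .
\end{equation}
We write $h=n^{-1/2}$, $\D_R=\{|\zeta|<R\}$ and $[\zeta]=1+|\zeta|$.

\subsection{Perturbation of a model kernel}
The model weights are $w(\zeta)=1$, $w_{a,u}(2\re\zeta)$ and $|\zeta|^{2\alpha}$. Let $K$ be the reproducing kernel of the entire functions in $L^2(we^{-|\zeta|^2}dA)$, and put $\mathcal K(\zeta,\eta)=K(\zeta,\eta)e^{-|\zeta|^2/2-|\eta|^2/2}$. There is an exponent $\mathsf c$ such that, for $R\ge1$ and every $A$,
\begin{equation}\label{decay}
\int_{\D_R}w\,dA\le CR^{\mathsf c},\qquad |\mathcal K(\zeta,\eta)|\le C_A[\eta]^{\mathsf c}[\zeta-\eta]^{-A}.
\end{equation}
For $w=|\zeta|^{2\alpha}$, the kernel is the Mittag-Leffler function $E_{1,1+\alpha}(\zeta\bar\eta)$, and \eqref{decay} follows from $E_{1,1+\alpha}(y)=y^{-\alpha}e^y+O(1/|y|)$.

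For $w=w_{a,u}(2\re\zeta)$, the Plancherel and Paley--Wiener theorems show that $c\mapsto e^{-\zeta^2/2}\int e^{y\zeta}c(y)\,dy$ is unitary from $L^2(\sqrt{2\pi}e^{y^2/2}\mathcal H(y)\,dy)$ onto the model space. The required bounds on vertical lines follow as in Lemma~\ref{tools}(a). Thus
\begin{equation}\label{model}
K(\zeta,\eta)=\frac{e^{\zeta\bar\eta}}{\sqrt{2\pi}}\int_\R\frac{e^{-(y-\zeta-\bar\eta)^2/2}}{\mathcal H(y)}\,dy .
\end{equation}
So $|\mathcal K|$ equals $e^{-(\re(\zeta-\eta))^2/2}$ times the modulus of the Fourier transform of $e^{-(y-\re(\zeta+\eta))^2/2}/\mathcal H(y)$ at frequency $\im(\zeta-\eta)$. All derivatives of $1/\mathcal H$ are $O([y]^{-a})$, and integration by parts gives \eqref{decay}.

Fix $\epsilon:=1/(4\mathsf c+6)$.

\begin{Lemma}\label{pert}
Let $\delta=h^c$ with $0<c\le1$, let $R\asymp\delta^{-\epsilon}$, and let $M\ge2$. Let $\Psi$ map $\D_R$ conformally into a fixed compact subset of $U$, with $|\Psi'|\asymp h$. Suppose $\Psi^*\mu=|Y|^2We^{-|\zeta|^2}dA$, where $Y$ is holomorphic, $n^{-C}\le|Y|^2e^{nQ\circ\Psi-|\zeta|^2}\le n^C$, and
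\[
\Bigl\|W-w\sum_{m<M}p_m\Bigr\|_{L^1(\D_R)}=O(\delta^{M/2}),\qquad p_0=1,\qquad |p_m|\le C(\delta[\zeta]^3)^m\ \text{ on }\C .
\]
Then, for $|\zeta_0|\le R/4$ and $z=\Psi(\zeta_0)$,
\[
R_n(z)|\Psi'(\zeta_0)|^2=W(\zeta_0)\Bigl(\sum_{m<M}\mathsf b_m(\zeta_0)+O(\delta^{(M-1)/2})\Bigr),
\]
where $\mathsf b_0(\zeta)=\mathcal K(\zeta,\zeta)$ and
\[
\mathsf b_m(\zeta)=\sum_{j\ge1}(-1)^j\sum_{\substack{m_1+\dots+m_j=m\\ m_l\ge1}}\int_{\C^j}\mathcal K(\zeta,\eta_1)\mathcal K(\eta_1,\eta_2)\cdots\mathcal K(\eta_j,\zeta)\prod_l(p_{m_l}w\,dA)(\eta_l).
\]
Moreover, for fixed $r>0$,
\begin{equation}\label{off}
e^{-nQ(z)}\int_{|z'-z|>r}|\mathbf K(z,z')|^2d\mu(z')\quad\text{is negligible.}
\end{equation}
\end{Lemma}

\begin{proof}
Set $W=w$ off $\D_R$. We have $R^{\mathsf c}\|W-w\|_{L^1}=O(\delta^{1/2})$. Consider the equation
\[
k=K(\cdot,\zeta_0)e^{-|\zeta_0|^2/2}-\int K(\cdot,\eta)k(\eta)(W-w)(\eta)e^{-|\eta|^2}dA(\eta).
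\]
By \eqref{decay}, for every $A$ the integral operator has norm $O(\delta^{1/2})$ with respect to the norm $\sup[\zeta-\zeta_0]^A|k|e^{-|\zeta|^2/2}$. Its Neumann series gives an entire solution with $|k|e^{-|\zeta|^2/2}\le C_AR^{\mathsf c}[\zeta-\zeta_0]^{-A}$. By construction, every $F$ in the model space satisfies
\begin{equation}\label{rep2}
\int F\bar k\,We^{-|\zeta|^2}dA=F(\zeta_0)e^{-|\zeta_0|^2/2}.
\end{equation}

Let $p\in\Pol_{N-1}$ have norm one, and put $F=Y\cdot(p\circ\Psi)$. By Lemma~\ref{tools}(a), $|F|e^{-|\zeta|^2/2}\le n^C$ on $\D_R$. The entire function $\widetilde F(\zeta)=\int_{\D_R}e^{\zeta\bar\eta-|\eta|^2}F(\eta)\,dA(\eta)$ obeys the same bound and lies in the model space. By the mean value property on disks of radius $R/4$, the quantity $|\widetilde F-F|e^{-|\zeta|^2/2}$ is negligible on $\D_{3R/4}$.

Let $\vartheta$ be a cutoff in $\D_{3R/4}$ equal to $1$ on $\D_{R/2}$, and put $k^*=(\vartheta k/Y)\circ\Psi^{-1}$. By \eqref{rep2} for $\widetilde F$ and the decay of $k$, the difference $\av{p,k^*}-F(\zeta_0)e^{-|\zeta_0|^2/2}$ is negligible. So is $\operatorname{dist}(k^*,\Pol_{N-1})$, by Lemma~\ref{tools}(b) with $\Phi=(N-1)\check Q/T$. By Lemma~\ref{tools}(c), $k^*$ is negligibly close to the representer of $p\mapsto F(\zeta_0)e^{-|\zeta_0|^2/2}$, which is a multiple of $\mathbf K(\cdot,z)$. This proves \eqref{off}. Comparing squared norms shows that $R_n|\Psi'|^2/W-k(\zeta_0)e^{-|\zeta_0|^2/2}$ is negligible.

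Finally, insert the expansion of $W$ into the Neumann series. Terms of total order $m$ are $O(R^{\mathsf c}\delta^{m/2})$, and the $L^1$ remainder contributes $O(R^{2\mathsf c}\delta^{M/2})$. By \eqref{decay}, extending the integrals from $\D_R$ to $\C$ costs a negligible error.
\end{proof}

\subsection{Three expansions of the one-point function}
Write $e^f=|z|^{2\alpha}\omega$. The symbol $\simeq$ means that, for each $A$, all sufficiently long partial sums have error $O(n^{-A})$.

\emph{Away from the singularities.} Let $z$ lie in a compact subset of $U$, at distance $d\ge h^{1-\epsilon/2}$ from the singularities of $f$. Apply Lemma~\ref{pert} with $w=1$, $\delta=h^{\epsilon/2}$, $\zeta_0=0$ and $\Psi=z+h\zeta/\sqrt{\Delta Q(z)}$. Absorb constants and the harmonic Taylor terms of $Q$ of degree at most two into $Y$. Let $p_m$ be the term of order $h^m$ in the Taylor expansion of $W$. The hypotheses hold because derivatives of $f$ of order $j\ge1$ are $O(d^{-j})$. Since $p_m$ has parity $(-1)^m$, the odd orders vanish, and
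\begin{equation}\label{outer}
R_n\simeq\sum_{k\ge0}n^{1-k}B_k[f].
\end{equation}
Here $B_k[f]$ is a polynomial, with smooth coefficients, in the derivatives of $f$ of positive order. Each monomial contains at most $2k$ differentiations of $f$. Adding a harmonic function to $f$ does not change $B_k[f]$, since it can be absorbed into $Y$.

These are the usual Bergman kernel coefficients. For $f=2L$, Lu's formulas \cite[Theorem 1.1]{Lu} in dimension one read $B_0=\Delta Q$, $B_1=-\Delta L$ and $B_2=-\frac23\Delta(\Delta L/\Delta Q)$. The substitution $Q\to Q-f/n$ converts them into
\begin{equation}\label{B}
B_0=\Delta Q,\qquad B_1[f]=\Delta(L-f),\qquad B_2[0]=\tfrac13\Delta(\Delta L/\Delta Q).
\end{equation}

\emph{Near the curve.} Let $\gamma(y)$ parametrize $\Gamma$ positively by arclength in the metric $4\Delta Q|dz|^2$, and let $\mathsf k(y)$ be its geodesic curvature. By Borel's lemma there are tubular coordinates $z=\Theta(t,y)$ with Taylor series $\sum_j\gamma^{(j)}(y)(-\mathrm it)^j/j!$ in $t$. In these coordinates $t<0$ in $\Omega$, $t$ is harmonic to infinite order on $\Gamma$, and $\mathsf d=t+\frac12\mathsf kt^2+O(t^3)$. Define $r_h$ by
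\[
h^2\int\mathfrak g(t)R_n\,dA=\int\mathfrak g(t)r_h(t)\,dt
\]
for all test functions $\mathfrak g$.

Fix $y$, and let $\Psi(\zeta)$ be a Taylor polynomial of $\gamma$ at $y$, evaluated at the increment $-2\mathrm ih\zeta$. Take $\delta=h$ and write $x=2\re\zeta$. If the degree is large, then $t\circ\Psi=hx+O(h^A)$ on $\D_R$, with $A$ as large as we like. Hence $w_{a,u}(t\circ\Psi/h)-w_{a,u}(x)$ is smaller in $L^1(\D_R)$ than any prescribed power of $h$. To see this, treat $|x|\le h^{A/2}$ and $|x|>h^{A/2}$ separately. For a given real $x_0$, adding a constant $O(h^A)$ to $\Psi$ arranges that $\Psi(x_0/2)=\Theta(hx_0,y)$.

Because $y$ is arclength, $\Delta(nQ\circ\Psi)=1+2h\mathsf kx+O(h^2|\zeta|^2)$. Absorb into $Y$ the factor $h^a|\Psi'|^2$, the harmonic Taylor terms of $nQ\circ\Psi$ of degree at most three, and the affine part of $(f-\log w_{a,u}(t))\circ\Psi$. Lemma~\ref{pert} applies with $w=w_{a,u}(x)$, with $p_m$ equal to $h^m$ times a polynomial, and with $p_1=-h\,\mathsf k(y)\,|\zeta|^2x$. Integrating over $y$, we get for $|x|\le h^{-\epsilon}$
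\begin{equation}\label{inner}
\frac{r_h(hx)}{w_{a,u}(x)}\simeq\sum_{m\ge0}h^m\frac{\beta_m(x)}{w_{a,u}(x)},\qquad
\beta_0=|\Gamma|_Q\,\beta_0^*,\qquad\beta_1=K_\Gamma\,\beta_1^* .
\end{equation}
The quotients $\beta_m/w_{a,u}$ are continuous, and $\beta_0^*,\beta_1^*$ depend only on $(a,u)$.

\emph{Near the origin, if $0\in U$.} Let $\xi$ be continuous, and smooth in polar coordinates. Here we put $r_h(t)=h^2\frac t\pi\int_0^{2\pi}(\xi R_n)(te^{\mathrm i\theta})\,d\theta$. Lemma~\ref{pert}, with $w=|\zeta|^{2\alpha}$, $\delta=h$ and $\Psi=h\zeta/\sqrt{\Delta Q(0)}$, gives the expansion in \eqref{inner} with $x^{2\alpha+1}$ in place of $w_{a,u}$. Now
\[
\beta_0=0,\qquad\beta_1(x)\,dx=\xi(0)\mathcal R_\alpha(y)\,dy,\qquad y=\Delta Q(0)x^2,\qquad\mathcal R_\alpha(y)=y^\alpha e^{-y}E_{1,1+\alpha}(y).
\]
The Laplace transform of $\mathcal R_\alpha$ is $(1+p)^{-\alpha}/p$, so
\begin{equation}\label{charge}
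\int_0^\infty(\mathcal R_\alpha-1)\,dy=-\alpha .
\end{equation}
If $\xi$ and $\omega$ are smooth at $0$, then $\beta_m=0$ for even $m$, by parity.

Both near the curve and near the origin, \eqref{outer} gives
\begin{equation}\label{outer2}
r_h(t)\simeq\sum_{k\ge0}(h/t)^{2k}\gamma_k(t),\qquad|t|\ge h^{1-\epsilon/2},
\end{equation}
where $\gamma_k$ is smooth, including at $t=0$. Write its Taylor series as $\sum_m\gamma_{k,m}t^m$.

\subsection{Matching and a sum rule}
The finite part $\fp$ of an integral is the constant term of its expansion in powers and logarithms of the cutoff. On $\R$ we use symmetric cutoffs.

\begin{Lemma}\label{match}
Let $\mathfrak g$ be smooth for $t>0$, supported in a small interval, and equal to $A\log t+B$ near $0$. Then
\begin{multline*}
\int_0^\infty\mathfrak g\,r_h\,dt\simeq\sum_kh^{2k}\fp\int_0^\infty\mathfrak g\,t^{-2k}\gamma_k\,dt
+\sum_mh^{m+1}\fp\int_0^\infty(A\log(hx)+B)\beta_m\,dx\\
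-\Bigl(\frac A2\log^2h+B\log h\Bigr)\sum_{k\ge1}\gamma_{k,2k-1}h^{2k}.
\end{multline*}
\end{Lemma}

\begin{proof}
For large $x$, choose $M$ well-separated values of $h$ in $[\frac12x^{-1/\epsilon},x^{-1/\epsilon}]$. Both \eqref{inner} and \eqref{outer2} apply at $t=hx$. Hence the polynomial
\[
\sum_{m<M}h^m\Bigl(\beta_m(x)-\sum_{k<M}\gamma_{k,m}x^{m-2k}\Bigr)
\]
is, at these values, smaller than any prescribed power of $h$ once $M$ is large. By Lagrange interpolation, $\beta_m(x)\sim\sum_k\gamma_{k,m}x^{m-2k}$ as $x\to\infty$.

Let $\Pi_{k,m}$ be the primitive of $(A\log t+B)t^{m-2k}$ with no constant term. Split the integral at $t_*=h^{1-\epsilon}$. The part over $t>t_*$ is the first series of the lemma minus $\sum_{k,m}\gamma_{k,m}h^{2k}\Pi_{k,m}(t_*)$. The part over $t<t_*$ is the second series plus the same double sum, except that $\Pi_{k,2k-1}(t_*)$ is replaced by $\Pi_{k,2k-1}(t_*)-\Pi_{k,2k-1}(h)$. The $(k,m)$ term, and the corresponding Taylor remainders, are $O(h^{2k\epsilon+(m+1)(1-\epsilon)}\log^2h)$. This justifies the truncations.
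\end{proof}

The next lemma shows that the curve produces no logarithms. Let $g_0=\mathfrak g(t)$ be supported in a thin tube around $\Gamma$, smooth off $\Gamma$, and equal to $\log w_{a,u}(t)$ near $\Gamma$. Let $f$ be smooth across $\Gamma$.

\begin{Lemma}\label{sumrule}
For the weight $e^{f+g_0}$, we have $\gamma_{k,2k-1}=0$ and $\fp\int_\R\beta_m\,dx=0$ for all $k$ and $m$.
\end{Lemma}

\begin{proof}
Let $\vartheta(t)$ be a cutoff equal to $1$ on a neighborhood of the tube. Let $\xi$ be either $g_0$, or a smooth real function whose gradient is supported in the tube. For the weight $e^{f+s\xi}$,
\[
\partial_s\int\vartheta R_n\,dA=\frac12\iint(\vartheta(z)-\vartheta(z'))(\xi(z)-\xi(z'))|\mathbf K(z,z')|^2d\mu\,d\mu .
\]
The integrand vanishes near the diagonal, and when neither point lies in $\operatorname{supp}\vartheta$. By \eqref{off}, the integral $\int\vartheta R_n\,dA$ is therefore independent of $s\in[0,1]$, up to a negligible error.

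For smooth $\xi$, \eqref{outer} now gives $\int\vartheta B_k[f+\xi]\,dA=\int\vartheta B_k[f]\,dA$. This identity is polynomial in $\xi$, so it holds for complex $\xi$ too. Take $\xi=\xi(t)$ with
\[
\xi'=\vartheta_1\frac a{t+\mathrm i\delta}+(1-\vartheta_1)\mathfrak g',
\]
where $\vartheta_1$ is a cutoff of small support, equal to $1$ near $0$. Let $\delta\downarrow0$. The Sokhotski--Plemelj formula for $(t+\mathrm i0)^{-j}$ gives
\[
\fp\int\vartheta\,t^{-2k}\gamma_k\,dt-\mathrm i\pi\gamma_{k,2k-1}=\int\vartheta B_k[f]\,dA .
\]
The imaginary part is the first claim.

Now apply Lemma~\ref{match} to $\vartheta$ on both sides of $\Gamma$. By the real part of the last identity, the first series is the expansion of $h^2\int\vartheta R_n\,dA$ for the weight $e^f$. By the case $\xi=g_0$, the second series must vanish.
\end{proof}

\begin{Proposition}\label{bulk}
Let $g$ have compact support in $U$, and the local regularity described in \eqref{omega} and Assumption~\ref{A}(4). Then $\log(\mathcal Z_N[Q,e^g]/\mathcal Z_N[Q,1])$ has an expansion \eqref{full}, without logarithms if $g$ is smooth at $0$. There are universal functions $\mathcal A_0,\mathcal A_1$ of $(u,a)$ such that
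\[
C_1=\int g\,\Delta Q\,dA,\qquad C_2=|\Gamma|_Q\mathcal A_0,\qquad
C_3=\frac{\mathcal D(g)}{8\pi}+\int g\,\Delta L\,dA-\alpha g(0)+K_\Gamma\mathcal A_1 .
\]
\end{Proposition}

\begin{proof}
Write $g=g_0+g_1$ with $g_0$ as above, so that $g_1$ is smooth across $\Gamma$. We integrate \eqref{diff} over $s\in[0,1]$ twice.

First turn on $g_1$. Use \eqref{outer} away from $0$, and Lemma~\ref{match} near $0$ with $\xi=g_1$, $A=0$, $B=1$. Since $B_1=O(1/|z|)$, we have $\gamma_{1,1}=0$. So logarithms occur only in the terms $n^{-k}\log n$, $k\ge1$. If $g_1$ is smooth at $0$, then so are all the $B_k$, and no logarithms occur. By \eqref{B} and \eqref{charge}, the expansion begins with
\[
n\int g_1\Delta Q\,dA+\int g_1\Delta L\,dA+\frac1{8\pi}\int|\nabla g_1|^2d^2z-\alpha g(0).
\]

Next turn on $g_0$, and use Lemma~\ref{match} on both sides of $\Gamma$. By Lemma~\ref{sumrule}, applied to $sg_0$, all terms containing $\log h$ vanish. By \eqref{B} and \eqref{inner}, the expansion begins with
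\[
n\int g_0\Delta Q\,dA+\sqrt n\,|\Gamma|_Q\mathcal A_0+\int g_0\Delta(L-g_1)\,dA-\frac12\fp\int g_0\Delta g_0\,dA+K_\Gamma\mathcal A_1',
\]
where $\mathcal A_0$ and $\mathcal A_1'$ are universal. Green's formula on $\{|t|>\delta\}$ gives
\begin{align*}
-\int g_0\Delta g_1\,dA&=\frac1{4\pi}\Bigl(\pv\int\nabla g_0\cdot\nabla g_1\,d^2z-u\oint_\Gamma\dn g_1|dz|\Bigr),\\
-\fp\int g_0\Delta g_0\,dA&=\frac1{4\pi}\fp\int|\nabla g_0|^2d^2z .
\end{align*}
In the second line we used that the flux of $\nabla t$ through $\{t=\pm\delta\}$ is constant to infinite order. Since $\mathsf d=t+\frac12\mathsf kt^2+O(t^3)$, symmetric cutoffs in $t$ and in $\mathsf d$ give the same finite part, and $\oint\dn g_{\rm reg}|dz|=\oint\dn g_1|dz|-aK_\Gamma/2$. The last term is absorbed into $\mathcal A_1$.
\end{proof}

\section{Proofs of Theorems \ref{Tcount}, \ref{Tmain} and \ref{TZ}}\label{proofs}

\subsection{Comparison with the Ginibre potential}
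We return to $\widehat Q=|z|^2+V$ from \eqref{V}, with $N=Tn$ and $L=\frac12\log\varrho$.

\begin{Lemma}\label{disk}
There is a constant $c$, independent of $\alpha$, such that
\begin{multline*}
\log\frac{\mathcal Z_N[\widehat Q,1]}{\mathcal Z_N[|z|^2,1]}=cn^2+n\int\bigl(2\alpha(\varrho-1)\log|z|-\varrho L\bigr)dA\\
+\frac1{12\pi}\int|\nabla L|^2d^2z+(\alpha+\alpha^2)L(0)+O(n^{-1}).
\end{multline*}
The remainder has a complete expansion in $1/n$.
\end{Lemma}

\begin{proof}
Let $Q_s=|z|^2+sV$ for $s\in[0,1]$, and put $\varrho_s=\Delta Q_s=e^{2L_s}>0$. For $j\ge(T-2)n$, let $\Phi_j$ equal $nQ_s$ on $|z|^2\le j/n$, and $j+j\log(n|z|^2/j)+nsV$ elsewhere. This is a $C^1$ subharmonic minorant of $nQ_s$. In particular, Section~\ref{local} applies to $Q_s$.

For $|z|^2\ge T-3$ write $V=\re\mathcal V$, with $\mathcal V$ holomorphic and $\mathcal V(\infty)=0$. For $(T-2)n\le j<N$, let $k=\vartheta_1z^je^{ns\mathcal V/2}$. Here $\vartheta_1$ is radial, vanishes for $|z|^2\le T-3$, and equals $1$ for $|z|^2\ge T-\frac52$. Angular integration gives $k\perp\Pol_{j-1}$. By Lemma~\ref{tools}(b), $k/\|k\|$ is exponentially close to $\Pol_j$, and hence to the $j$-th orthonormal polynomial. The measure $|k|^2d\mu$ is radial and independent of $s$.

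By Lemma~\ref{tools}(a) and the maximum principle, the degrees $j<(T-2)n$ contribute negligibly to $R_n$ on $|z|^2\ge T-1$. For the same reason, $R_n\le e^{-cn|z|^2}$ outside a large disk. So on $|z|^2\ge T-1$, the function $R_n$ is radial and independent of $s$, up to an error negligible in $L^1((1+|z|)dA)$.

Let $\vartheta$ be a radial cutoff in $\operatorname{int}\widehat S$, equal to $1$ for $|z|^2\le T-1$. The circular means of $V$ vanish for $|z|^2\ge T-3$. Thus, up to a negligible error,
\[
\partial_s\log\mathcal Z_N[Q_s,1]=-n\int\vartheta VR_n\,dA .
\]
Apply \eqref{outer} and Lemma~\ref{match}. The $B_k$ are smooth at $0$, and $\beta_m=0$ for even $m$. So there is a complete expansion in integer powers of $n$, for every $\alpha$. It remains to identify its first terms.

Let $\alpha=0$. By \eqref{B} and $\Delta V=\partial_s\varrho_s=2\varrho_s\partial_sL_s$, the coefficients of $n$ and $1$ are
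\[
-\int V\Delta L_s\,dA=-\partial_s\int\varrho_sL_s\,dA,\qquad
-\frac23\int\partial_sL_s\,\Delta L_s\,dA=\partial_s\frac1{12\pi}\int|\nabla L_s|^2d^2z .
\]
In the first identity we used $\int\Delta V\,dA=0$.

For general $\alpha$, differentiate the left side of the lemma in $\alpha$. Up to a negligible error, this gives $\int\vartheta\log|z|^2\,(R_n|_{s=1}-R_n|_{s=0})\,dA$. By Lemma~\ref{match}, each of the two integrals has the inner term
\[
\int_0^\infty\log\frac y{n\varrho_s(0)}\,(\mathcal R_\alpha(y)-1)\,dy .
\]
Using \eqref{charge} and $\int\log|z|^2\Delta L\,dA=L(0)$, the derivative equals
\[
n\int(\varrho-1)\log|z|^2dA+(1+2\alpha)L(0)+o(1).
\]
Integrating in $\alpha$ completes the proof.
\end{proof}

\subsection{Real values of $u$}
For the moment, read $C_2$ and $C_3$ with the constants $\mathcal A_0,\mathcal A_1$ in place of their claimed values. The left side of \eqref{barnes} is $\log\mathcal Z_N[|z|^2,1]$. Combine it with Lemma~\ref{disk} and Proposition~\ref{bulk}. Since $L$ and $\log\widetilde\omega$ vanish near $\partial\widehat S$, and $\capa\widehat S=\sqrt T$, we obtain
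\begin{multline*}
\log\mathcal Z_N[\widehat Q,\widetilde\omega]=cn^2+\frac N2\log\frac{2\pi}n+n\int_{\widehat S}\bigl(\log(|z|^{2\alpha}\widetilde\omega)-L\bigr)\varrho\,dA+C_2\sqrt n\\
+\Bigl(\frac{\alpha^2}2-\frac1{12}\Bigr)\log n+\zeta'(-1)+\frac\alpha2\log2\pi-\log G(1+\alpha)+\mathcal C(\widehat S)+O(n^{-1/2}).
\end{multline*}
The remainder has a complete expansion of the asserted type.

We claim that $\mathcal C(\widehat S)-\mathcal C(S)=\mathcal F(\widehat S)-\mathcal F(S)$. Neither side changes if $g$ and $2\alpha\log|z|$ are smoothed within a compact subset of $\operatorname{int}S$. For smooth functions, the bilinear form of $\mathcal D$ is
\[
\mathcal D(\xi,\eta)=-4\pi\int_S\xi\,\Delta\eta\,dA+\oint_{\partial S}\xi\,\dn(\eta-\eta^S)|dz| .
\]
Hence $\mathsf e(g)=\frac1{8\pi}\oint\dn g\,|dz|-\frac1{4\pi}\mathcal D(g,L)$. If $\eta$ is the smoothed $2\alpha\log|z|$, then $\eta-\eta^S$ vanishes in the holes and equals $2\alpha\log|\phi_0|$ in $H_0$. So $\eta^S(\infty)=2\alpha\log\capa S$, and $\mathcal D(\xi,\eta)=4\pi\alpha\,\xi^S(\infty)$ up to a term that is the same for $S$ and $\widehat S$. Expanding $\mathcal D(g+\eta-L)$ proves the claim.

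Now subtract Proposition~\ref{fill} and add Stirling's series for $\log n!$. The coefficient of $n^2$ does not depend on $\alpha$ or $\omega$, so it equals $-I_Q[\sigma_Q]$ by the classical leading-order result \cite{HM}. This gives Theorem~\ref{TZ}. Subtracting the case $\omega\equiv1$ gives \eqref{main} and \eqref{full}.

To find the universal constants, take $Q=|z|^2$ and a centered circle, for which $|\Gamma|_Q$ and $K_\Gamma$ are nonzero. Appendix~\ref{radial} proves \eqref{main} independently in this case. Therefore
\[
\mathcal A_0=\frac{\mathcal I_0}{4\pi},\qquad\mathcal A_1=\frac1{2\pi}\Bigl(\frac{\mathcal I_1}3-\frac{(a+2)u}{12}\Bigr).
\]
Theorem~\ref{Tcount} is Proposition~\ref{bulk} with $T=1$ and $g=u\mathbf 1_\Omega$, because $\mathcal D(g)=0$ and $\int_\Omega\Delta L\,dA=K_\Gamma/4\pi-\frac12$.

\subsection{Complex values of $u$}\label{complex}
Let $\lambda_j\in(0,1)$ be the eigenvalues of the compression of $\mathbf 1_\Omega$ to $\Pol_{n-1}$, for the measure with $u=0$. Then
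\[
\mathcal E_{n,u,a}=\mathcal E_{n,0,a}\prod_{j=1}^n(1-\lambda_j+\lambda_je^u).
\]
So $\log\mathcal E_{n,u,a}$ is holomorphic in $\Sigma$, and is $O(n)$ on compact subsets. By the two-constants theorem, for each compact $X\subset\Sigma$ there are $\theta>0$, a compact $X'\subset\Sigma$ and a real interval $I$ such that every holomorphic $F$ satisfies
\begin{equation}\label{two}
\sup_X|F|\le\bigl(\sup_I|F|\bigr)^\theta\bigl(\sup_{X'}|F|\bigr)^{1-\theta}.
\end{equation}

Truncate \eqref{full} after a pure power of $n$, keeping $M$ terms, and write it for $n,2n,\dots,2^{M-1}n$. Dropping the remainders gives an invertible confluent Vandermonde system for the coefficients. For a fixed coefficient $C$, its solution $C^{(n)}(u)$ is holomorphic in $\Sigma$. It is $O(n^A)$ on compact sets, with $A$ independent of $M$. On $I$ we have $C^{(n)}-C=O(n^{-A'})$, where $A'\to\infty$ as $M\to\infty$. For large $M$, \eqref{two} gives $C^{(2n)}-C^{(n)}=O(1/n)$ on $X$. So $C^{(2^k)}$ converges uniformly on $X$, and every coefficient extends holomorphically to $\Sigma$.

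The remainders in \eqref{full} are thus holomorphic and $O(n)$ on compact sets. On $I$ they are smaller than any prescribed power of $n$ once enough terms are kept. Applying \eqref{two} to them proves the expansions in $\Sigma$. The explicit formulas persist by analytic continuation. \qed

\appendix
\section{Radial potentials and consistency with \cite{N1}}\label{radial}

We prove the last assertion of Theorem~\ref{Tmain}, for $u\in\Sigma$, without using Sections~\ref{global}--\ref{proofs}. Write $Q(z)=q(|z|)$, $g(r)=\log w_{a,u}(r-\rho)$ and $\lambda(r)=r\partial_r\log\Delta Q(r)$. By rotational symmetry,
\[
\mathcal E_{n,u,a}=\prod_{j=0}^{n-1}\mathbb E\,\omega(X_j),
\]
where $X_j$ has density proportional to $e^{-nV_\tau}$ on $(0,\infty)$, with $V_\tau=q-2\tau\log r$ and $\tau=(j+\alpha+\frac12)/n$. Values of $X_j$ beyond a neighborhood of $[0,r_1]$ contribute exponentially little. The factor $j=0$ has logarithm $g(0)+O(n^{-1/2})$.

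For $j\ge1$, let $r\asymp\sqrt\tau$ be the minimum point of $V_\tau$, so that $d\tau=2r\Delta Q(r)\,dr$. Put
\[
\sigma=(4n\Delta Q(r))^{-1/2},\qquad\varepsilon=\sigma/r\asymp j^{-1/2},\qquad x=(r-\rho)/\sigma .
\]
We have $V_\tau''(r)=4\Delta Q(r)$ and $V_\tau'''(r)=4\Delta Q(r)(\lambda(r)-1)/r$. Also $V_\tau(r')-V_\tau(r)\ge c(r'-r)^2$ on a neighborhood of $[0,r_1]$, and $V_\tau^{(k)}(r')=O(r^{2-k})$ for $r'\asymp r$ and $k=4,5$. So $(X_j-r)/\sigma$ has density
\[
\frac{e^{-y^2/2}}{\sqrt{2\pi}}\Bigl(1+\frac{\varepsilon(1-\lambda)}6y^3+\varepsilon^2P(y)\Bigr)+O(\varepsilon^3e^{-cy^2}).
\]
Here $P$ is an even polynomial with bounded coefficients and Gaussian mean zero, and the remainder has integral zero.

If a function with Gaussian decay annihilates polynomials of degree less than $k$, its integral against $w_{a,u}(x+\cdot)$ is $O([x]^{a-k})$. Moreover $|\mathcal H(x)|\asymp[x]^a$ and $\varepsilon/[x]=O(n^{-1/2})$. Hence
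\begin{equation}\label{term}
\log\mathbb E\,\omega(X_j)=g(r)+\mathcal G(x)+\frac{\varepsilon(1-\lambda)}6\,\frac{3\mathcal H'+\mathcal H'''}{\mathcal H}(x)+O\Bigl(\frac{\varepsilon^2}{[x]^2}+\frac{\varepsilon^3}{[x]}\Bigr).
\end{equation}
For $r<\rho/2$ we have $[x]\asymp\sqrt n$. For $r\ge\rho/2$ we have $\varepsilon\asymp n^{-1/2}$ and $|x|\asymp|j-j_*|/\sqrt n$ for some real $j_*$. So the errors in \eqref{term} sum to $O(n^{-1/2})$.

We replace the sum over $j\ge1$ by $n\int d\tau$ over $[(1+\alpha)/n,\,1+\alpha/n]$. The function $g+\mathcal G=a\log\sigma+\log\mathcal H(x)$ has second $\tau$-derivative $O(\tau^{-3/2}+n[x]^{-2})$. The third term of \eqref{term} has total variation $O(n^{-1/2})$. So the midpoint rule costs $O(n^{-1/2})$. In the rest of the computation, $\approx$ denotes equality up to $O(n^{-1/2})$.

The term $g(r)$, together with $j=0$, gives $nC_1+\alpha(g(r_1)-g(0))$. Near $\rho$, the variable $t=x/\sqrt n$ satisfies $d\tau=(\rho\sqrt{\Delta Q(\rho)}+\frac t2+O(t^2))\,dt$. Subtract the tails $\frac{a(a-1)}{2x^2}$ and $\frac ax$ from $\mathcal G$ and $\mathcal H'/\mathcal H$. The differences are $O(x^{-4})$ and $O(x^{-3})$, and $\mathcal H'''/\mathcal H=O(x^{-3})$. Since $\pv\int_\R\mathcal H'/\mathcal H\,dx=-u$, we get
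\begin{align*}
n\int\mathcal G\,d\tau&\approx\sqrt n\,\rho\sqrt{\Delta Q(\rho)}\,\mathcal I_0+\frac{\mathcal I_1}2+\frac{a(a-1)}4\,\mathcal J,\\
n\int\frac{\varepsilon(1-\lambda)}2\frac{\mathcal H'}{\mathcal H}\,d\tau&\approx-\frac{1-\lambda(\rho)}4\,u+\frac a4\pv\int_0^{r_1}\frac{1-\lambda(r)}{r-\rho}\,dr,\\
n\int\frac{\varepsilon(1-\lambda)}6\frac{\mathcal H'''}{\mathcal H}\,d\tau&\approx\frac{1-\lambda(\rho)}{12}\int_\R\frac{\mathcal H'''}{\mathcal H}\,dx,
\end{align*}
where
\[
\mathcal J:=\fp\int_0^{r_1}\frac{r\,dr}{(r-\rho)^2}=\log\frac{r_1-\rho}\rho-\frac{r_1}{r_1-\rho}.
\]
Homogeneity of $w_{a,u}$ gives $\mathcal H''+x\mathcal H'=a\mathcal H$. Thus $\mathcal H'''/\mathcal H=x^2\mathcal G'+(a-1)\mathcal H'/\mathcal H$, whose integral is $-2\mathcal I_1-(a-1)u$. This proves \eqref{main}, with the stated $C_1$ and $C_2$ and with
\begin{multline}\label{C3rad}
C_3=\alpha(g(r_1)-g(0))+\frac{a(a-1)}4\,\mathcal J+\frac a4\pv\int_0^{r_1}\frac{1-\lambda(r)}{r-\rho}\,dr\\
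+\frac{2+\lambda(\rho)}6\,\mathcal I_1-\frac{(a+2)(1-\lambda(\rho))}{12}\,u .
\end{multline}
This is the constant of \cite{N1}, rearranged. On the other hand, in the radial case $K_\Gamma=\pi(2+\lambda(\rho))$, $g^S(\infty)=g(r_1)$, and
\[
\frac{\mathcal D(g)}{8\pi}=\frac{a^2}4\,\mathcal J+\frac{au\lambda(\rho)}8,\qquad
\mathsf e(g)=\frac a4\,\frac{r_1}{r_1-\rho}-\frac a4\pv\int_0^{r_1}\frac{\lambda(r)}{r-\rho}\,dr-\frac{u\lambda(\rho)}4 .
\]
Substituting these into \eqref{C3} gives \eqref{C3rad}. \qed

\end{document}
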